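\documentclass[12pt]{article}
\usepackage[top=1in, bottom=1.25in, left=1in, right=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\tr}{tr}

\title{Nearly Tight Lower Bound for the Littlewood Problem Modulo a Prime}
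\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how small the Fourier $\ell^1$ norm of a subset of $\bbZ/p\bbZ$ can be when its density is bounded away from $0$ and $1$. An interval has norm $O(\log p)$, and the Littlewood--Gowers problem asks whether this is the least possible. We prove a lower bound of $\Omega(\log p/\log\log p)$, which determines the exponent of $\log p$. The best earlier bound we know of is the $(\log p)^{1/2-o(1)}$ of Sanders. The proof adapts the strategy that Grossman, Gupta and Sellke used for pseudo-deterministic approximate counting.
\end{abstract}

\section{Introduction}

Littlewood conjectured that the exponential sum of any $N$ distinct integers has $L^1$ norm $\Omega(\log N)$, so that an interval is extremal up to a constant. This was proved by Konyagin \cite{Kon81} and by McGehee, Pigno and Smith \cite{MPS81}.

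The same question can be asked modulo a prime $p$. For $A\subseteq\bbZ_p=\bbZ/p\bbZ$, the quantity of interest is
\[
\|\wh{1_A}\|_1=\frac1p\sum_{r\in\bbZ_p}\Big|\sum_{a\in A}e^{2\pi i ra/p}\Big|.
\]
If $A$ contains about half of the residues, must $\|\wh{1_A}\|_1$ be $\Omega(\log p)$? This is known as the Littlewood--Gowers problem. The proofs over $\bbZ$ use the ordering of the integers, and a dense subset of $\bbZ_p$ has no first element from which to start them. Green and Konyagin \cite{GK09} proved a lower bound of $(\log p)^{1/3-o(1)}$, and Sanders \cite{San07} raised it to $(\log p)^{1/2-o(1)}$. We show that the correct exponent is $1$.

\begin{theorem}[Informal]
Every subset of $\bbZ_p$ with density bounded away from $0$ and $1$ has Fourier $\ell^1$ norm $\Omega(\log p/\log\log p)$.
\end{theorem}

\noindent This falls short of the conjectured bound by a factor of $\log\log p$, which we have not been able to remove.

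\paragraph{Connection to Pseudo-Determinism.}
A randomized algorithm is \emph{pseudo-deterministic} if on every input it gives some canonical output with probability at least $2/3$. Grossman, Gupta and Sellke \cite{GGS23} proved that such an algorithm needs $\Omega(\log N)$ bits to count approximately up to $N$. Their idea is that a mixture of periodic behaviors cannot stay close to $\{0,1\}$ everywhere unless it is itself periodic. They exploit this in three steps:
\begin{itemize}
\item A sum of many independent return times is nearly flat along a progression, which produces the periodic parts.
\item The prime powers common to many of the periods are divided out.
\item What remains is too independent to have large variance, and this contradicts the discrete intermediate value theorem.
\end{itemize}
A set of small Fourier $\ell^1$ norm is also a $\{0,1\}$-valued mixture of periodic behaviors, namely characters. Our proof has a counterpart to each of these steps. The tools are different, because our mixture has signs and large total weight, and all of its nonconstant parts have period $p$.

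\subsection{Related Work}

\paragraph{Prior Work on the Littlewood Problem Modulo a Prime.}
The use of an intermediate value argument in this problem is due to \cite{GK09}. Both \cite{GK09} and \cite{San07} average $1_A$ over a Bohr set, find a point where the average is far from $0$ and $1$, extract some Fourier mass there, and repeat on a smaller Bohr set. Roughly speaking, if the norm is $M$ then \cite{San07} uses about $M$ frequencies and up to $M$ rounds. Each round narrows the Bohr set in every frequency, so the argument needs $\log p$ to exceed $M^2$. We use no Bohr sets. We do keep a device from \cite{San07}, going back to M\'ela \cite{Mel82}, which bounds the linear term of a bounded power series by the logarithm of the sum of its absolute coefficients.

Sparse subsets of $\bbZ_p$ were studied in \cite{KS15,Sch17}, and we do not treat them. In general abelian groups, the quantitative idempotent theorem \cite{GS08,San20} writes a Boolean function of norm $M$ exactly as a signed sum of $\exp(M^{4+o(1)})$ coset indicators. Theorem~\ref{thm:structure} below gives only an approximation, but with exponent $M\log M$.

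\paragraph{Prior Work on Pseudo-Determinism and Entropy.}
Pseudo-deterministic counting was posed as a problem in \cite{GGMW20}. Concurrently with \cite{GGS23}, a bound of $\Omega(\sqrt{\log N/\log\log N})$ was obtained in \cite{BKKS23} through one-way communication. The decisive random variables defined below are close relatives of the good sets of stable regularity \cite{MS14,TW19}.

Three other ideas come from elsewhere. Choosing a measure by a free-energy optimization is standard in mean-field theory; see for example \cite{Eld18}. Testing an extremal distribution against its own conditionings is the method of \cite{GGMT25}. The decay of the entropy increments of a random walk goes back to \cite{KV83}. The one deep external result we use is Talagrand's comparison theorem \cite{Tal87}.

\subsection{Main Result}

Throughout, $G$ is a finite abelian group, logarithms are natural, and $C$ denotes an absolute constant that may change from line to line. For $f:G\to\bbR$ we write $f=\sum_\chi \wh f(\chi)\chi$, summing over the characters of $G$, and $\|\wh f\|_1=\sum_\chi|\wh f(\chi)|$.

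\begin{theorem}
\label{thm:main}
There is an absolute constant $c>0$ such that for every prime $p\ge3$, every $\alpha\in(0,1/2]$ and every $A\subseteq\bbZ_p$ with $\alpha\le|A|/p\le1-\alpha$,
\[
\|\wh{1_A}\|_1\ \ge\ \frac{c\,\alpha^2}{\log(2/\alpha)}\cdot\frac{\log p}{\log\log p}.
\]
\end{theorem}

This is a special case of a statement about all finite abelian groups.

\begin{theorem}
\label{thm:structure}
Let $f:G\to\{0,1\}$ satisfy $\|\wh f\|_1\le M$, where $M\ge2$, and let $\eps\in(0,1/3]$. Then there is a subgroup $P\le G$ with
\[
\log[G:P]\le C\eps^{-2}\log(1/\eps)\,M\log M
\]
such that $f$ agrees with a $P$-periodic function $G\to\{0,1\}$ on all but at most $\eps|G|$ points.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:structure}]
Take $\eps=\alpha/2$ and $M=2\|\wh{1_A}\|_1$, which is at least $2\|1_A\|_\infty=2$. A constant function differs from $1_A$ on at least $\alpha p$ points, so $P\ne\bbZ_p$. Hence $P$ is trivial, and $\log p\le C\alpha^{-2}\log(2/\alpha)M\log M$. Either $M>\log p$ or $\log M\le\log\log p$, and the bound follows in both cases.
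\end{proof}

\begin{remark}
For a small fixed $\eps$, the bound in Theorem~\ref{thm:structure} is optimal up to the factor $\log M$, as Example~2 shows. This factor, and with it the $\log\log p$, arises only in Lemma~\ref{lem:variance}.
\end{remark}

The second half of our argument loses only a constant factor. As a by-product, it extends the constant-factor case of \cite{GGS23} to quantum memory, which a Markov chain does not describe.

\begin{corollary}
\label{cor:quantum}
Fix an integer $K\ge2$. Consider a streaming algorithm that applies the same quantum channel to its $q$ qubits of memory for each element, and then measures them to output a bit. Suppose that for every $t\le4KN$, its output after $t$ elements equals some value $F(t)$ with probability at least $2/3$, where $F(t)=1$ for $t\le N$ and $F(t)=0$ for $t\ge KN$. Then $q=\Omega_K(\log N)$.
\end{corollary}

\subsection{Random Shift Formulation}

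We view $f$ as a randomized algorithm which, on input $y$, draws a random shift $W$ and outputs $f(y+W)$. We then ask for this algorithm to be pseudo-deterministic.

\begin{definition}
Let $f:G\to\{0,1\}$ and $\delta\in[0,1/3]$. A random element $W$ of $G$ is \emph{$\delta$-decisive} for $f$ if there is a function $g:G\to\{0,1\}$, called the \emph{canonical output}, such that
\[
\bbP[f(y+W)\ne g(y)]\le\delta\qquad\text{for every }y\in G.
\]
The \emph{deficiency} of $W$ is $\Delta(W)=\log|G|-H(W)$, where $H$ is Shannon entropy.
\end{definition}

A constant shift is always decisive, but has deficiency $\log|G|$. The deficiency plays the role of the memory of the algorithm. We prove the following two statements.

\begin{proposition}
\label{prop:exists}
Let $f:G\to\{0,1\}$ satisfy $\|\wh f\|_1\le M$, where $M\ge2$, and let $\delta\in(0,1/3]$. Then some $W$ with $\Delta(W)\le C\delta^{-2}M\log M$ is $\delta$-decisive for $f$.
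\end{proposition}

\begin{proposition}
\label{prop:periodic}
Let $\eps\in(0,1/3]$, and let $W$ be $(\eps/2)$-decisive for $f:G\to\{0,1\}$. Then there is a subgroup $P\le G$ with $\log[G:P]\le C\log(1/\eps)\Delta(W)$ such that $f$ agrees with a $P$-periodic function $G\to\{0,1\}$ on all but at most $\eps|G|$ points.
\end{proposition}

Theorem~\ref{thm:structure} follows by applying the first with $\delta=\eps/2$ and then the second.

\section{Technical Overview}

\subsection{Illustrative Examples}

\paragraph{Example 1: An Interval.}
Let $f$ be the indicator of $\{1,\dots,(p-1)/2\}$ for a large prime $p$. Its coefficient at frequency $r$ is at most $1/(2|r|)$ in absolute value for $0<|r|<p/2$, so $\|\wh f\|_1=O(\log p)$. If $W$ is uniform on a long interval, then $\E f(y+W)$ moves gradually between $0$ and $1$ as $y$ increases. Thus $W$ is not decisive.

The same obstruction applies to any set of density close to $1/2$. Suppose $W$ is decisive and the total variation distance $\TV(W,W+h)$ is less than $1/3$ for some $h\ne0$. Then $\E f(y+W)$ cannot jump across $(1/3,2/3)$ when $y$ is replaced by $y+h$. Since $h$ generates $\bbZ_p$, the canonical output is constant, which is inconsistent with the density of the set. It therefore suffices to find a shift that is decisive and also flat in one direction.

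\paragraph{Example 2: The Address Function.}
Let $G=\mathbb F_2^k\times\mathbb F_2^{2^k}$ and $f(a,z)=z_a$. Then $1-2f$ has $4^k$ nonzero Fourier coefficients, each of absolute value $2^{-k}$, and $M=\|\wh f\|_1=(2^k+1)/2$. Fixing the value of one character costs one bit of deficiency and appears to account for only about $1/M$ of the Fourier mass. This suggests a total cost of $M^2$. In fact these characters span a space of dimension $k+2^k=O(M)$, so a cost of $O(M)$ fixes them all. We must show that boundedness of $f$ always forces a saving of this kind.

A cost of $\Omega(M)$ is necessary. Suppose $f$ is $1/10$-close to a $P$-periodic function and $(b,u)\in P$. Shifting by $(b,u)$ then changes $f$ on at most a fifth of the points. This forces $b=0$, and forces $u$ to have Hamming weight at most $2^k/5$. Hence $\log[G:P]=\Omega(M)$.

\subsection{Proof Outline}

\paragraph{Dividing Out the Common Structure.}
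In \cite{GGS23} one passes to a progression on which no prime divides too many of the remaining periods. In our setting we choose a distribution $\mu$ that maximizes
\[
\sum_\chi|\wh f(\chi)|\,|\E_\mu\chi|^2+\kappa H(\mu)
\]
for a small parameter $\kappa$. The first term rewards $\mu$ for making characters nearly constant. It is at most $M$, so $\mu$ has deficiency at most $M/\kappa$. At the maximum, no further conditioning can capture much Fourier mass cheaply. We show that this makes the weighted vector of characters subgaussian under $\mu$, with variance parameter $O(\kappa)$.

\paragraph{Variance of the Remaining Part.}
Let $X,X'$ be independent with law $\mu$. For each $y$, the value $f(y+X+X')$ is an inner product of two such vectors. Subgaussianity alone bounds the variance of its bilinear part by $O(\kappa M)$, which would lead to the exponent $1/2$. Using that the inner product is also bounded, we improve this to $O(\kappa\log M)$. To do so we couple both vectors to Gaussians, correlate the Gaussians, and differentiate in the correlation. It follows that $X+X'$ is decisive when $\kappa$ is a small multiple of $1/\log M$.

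\paragraph{Flattening by Independent Steps.}
A decisive shift need not be flat in any direction, so we add independent steps to it. Each step is chosen to be decisive for the current canonical output, and the errors of successive steps decrease geometrically. The entropy of the sum is bounded, so eventually a new step barely changes its law. By the argument of Example~1, the likely values of that step then differ by exact periods of the canonical output.

It remains to ensure that the steps have large entropy even though they are ever more decisive. We charge the entropy lost by each step to the entropy gained by the sum, which is at most $\Delta(W)$ in total.

\section{Proof of Theorem \ref{thm:structure}}

We write $\KL$ for relative entropy and $I$ for mutual information. We use Pinsker's inequality in the form $\KL\ge2\,\TV^2$.

\subsection{Dividing Out the Common Structure}

Let $f$ and $M$ be as in Proposition~\ref{prop:exists}. Regard the space of complex vectors indexed by characters as $\bbR^d$, where $d=2|G|$, with inner product $\la z,z'\ra=\mathrm{Re}\sum_\chi z_\chi\overline{z'_\chi}$. Write $\wh f(\chi)=|\wh f(\chi)|e_\chi$ with $|e_\chi|=1$, and define
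\[
U(x)_\chi=|\wh f(\chi)|^{1/2}\chi(x),\qquad (R_yz)_\chi=\overline{e_\chi\chi(y)z_\chi}.
\]
Each $R_y$ is an orthogonal map of $\bbR^d$. For all $x,x',y\in G$ we have $|U(x)|^2\le M$ and, by Fourier inversion,
\begin{equation}
\label{eq:factor}
f(y+x+x')=\la U(x),R_yU(x')\ra.
\end{equation}
The map $U$ does not depend on $y$. This is what lets a single distribution serve every input.

\begin{lemma}
\label{lem:gibbs}
For every $\kappa>0$ there is a random element $X$ of $G$ with $\Delta(X)\le M/\kappa$ such that, with $m=\E U(X)$,
\[
\E\exp\la\theta,U(X)-m\ra\le\exp(\kappa|\theta|^2/4)\qquad\text{for all }\theta\in\bbR^d.
\]
\end{lemma}

\begin{proof}
For a distribution $\rho$ on $G$, let $m_\rho=\E_\rho U$ and $J(\rho)=|m_\rho|^2+\kappa H(\rho)$. Let $\mu$ maximize $J$, let $X\sim\mu$, and put $m=m_\mu$. Comparison with the uniform distribution gives $M+\kappa H(\mu)\ge\kappa\log|G|$, that is, $\Delta(X)\le M/\kappa$.

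Define the distribution $\mu_0(x)=Z^{-1}\exp(2\la U(x),m\ra/\kappa)$. For every $\rho$,
\[
\kappa\KL(\rho\|\mu_0)=\kappa\log Z-\kappa H(\rho)-2\la m_\rho,m\ra .
\]
Therefore
\[
J(\rho)=|m_\rho-m|^2-\kappa\KL(\rho\|\mu_0)+J_0,\qquad\text{where } J_0=\kappa\log Z-|m|^2.
\]
In particular $J(\mu_0)\ge J_0$, while $J(\mu)=J_0-\kappa\KL(\mu\|\mu_0)$. Maximality of $\mu$ forces $\mu=\mu_0$ and $J(\mu)=J_0$. Hence
\[
|m_\rho-m|^2\le\kappa\KL(\rho\|\mu)\qquad\text{for every }\rho.
\]
The Gibbs variational principle now gives
\[
\log\E e^{\la\theta,U(X)-m\ra}=\max_\rho\big(\la\theta,m_\rho-m\ra-\KL(\rho\|\mu)\big)\le\max_{t\ge0}\big(|\theta|t-t^2/\kappa\big)=\frac{\kappa|\theta|^2}4.\qedhere
\]
\end{proof}

\subsection{Variance of the Remaining Part}

The proof of the next lemma is deferred to Section~\ref{sec:variance}.

\begin{lemma}
\label{lem:variance}
There is an absolute constant $C_1$ with the following property. Let $V,V'$ be independent copies of a finitely supported random vector in $\bbR^d$, let $R$ be orthogonal, and let $\kappa>0$ and $M\ge2$. Suppose that:
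\begin{enumerate}
\item $\E\exp\la\theta,V\ra\le\exp(\kappa|\theta|^2/4)$ for all $\theta\in\bbR^d$;
\item $\E|V|^2\le M$;
\item $|\la v,Rv'\ra|\le2$ for all $v,v'$ in the support of $V$.
\end{enumerate}
Then $\E\la V,RV'\ra^2\le C_1\kappa\log M$.
\end{lemma}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:exists}}]
Take $X$ from Lemma~\ref{lem:gibbs} with $\kappa=\delta^2/(36C_1\log M)$. Let $X'$ be an independent copy, and put $W=X+X'$. Then $\Delta(W)\le\Delta(X)\le M/\kappa$, as required.

Fix $y\in G$, and let $B=f(y+X+X')$ and $\beta=\E B$. Put $r(x)=\E f(y+x+X')\in[0,1]$, and let $a=r(X)-\beta$ and $a'=r(X')-\beta$. Since $B$ is symmetric in $X$ and $X'$, it has the orthogonal decomposition
\[
B=L+Q,\qquad L=\beta+a+a',\qquad Q=B-r(X)-r(X')+\beta.
\]
By \eqref{eq:factor}, $Q=\la U(X)-m,R_y(U(X')-m)\ra$. We always have $|Q|\le2$, and $\E|U(X)-m|^2\le M$. So Lemma~\ref{lem:variance} applies and gives
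\[
\eta:=\E Q^2\le\delta^2/36.
\]

We control the linear part using $B^2=B$, which rearranges to
\[
L^2-L=Q(1-B-L).
\]
Here $L=r(X)+r(X')-\beta\in[-1,2]$, so $|1-B-L|\le2$. Multiply both sides by $aa'$ and take expectations. As $a$ and $a'$ are independent with mean zero, the left side becomes $2(\E a^2)^2$. By Cauchy--Schwarz, the right side is at most $2\sqrt\eta\,\E a^2$. Thus $\E a^2\le\sqrt\eta$, and
\[
\beta(1-\beta)=\mathrm{Var}(B)=2\E a^2+\eta\le3\sqrt\eta\le\delta/2.
\]
It follows that $\min(\beta,1-\beta)\le\delta$. Since $y$ was arbitrary, $W$ is $\delta$-decisive.
\end{proof}

\subsection{Flattening by Independent Steps}

In this subsection $f:G\to\{0,1\}$ is arbitrary. We first show how to choose one step.

\begin{lemma}
\label{lem:step}
Let $W$ be $(1/3)$-decisive for $f$ with canonical output $g$, and let $\lambda\ge19$. Suppose $X$ maximizes $H(X)-\lambda H(X+W)$ among random elements of $G$ independent of $W$. Then $X$ is $e^{1-\lambda/9}$-decisive for $g$.
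\end{lemma}

\begin{proof}
Fix $y$ and let $B=g(y+X)$. Let $\beta\le1/2$ be the probability of the less likely value of $B$. We must show that $\beta\le e^{1-\lambda/9}$, and may assume $\beta>0$.

The two conditional laws of $X$ given $B$ are candidates in the maximization. Averaging over them gives
\[
H(X\mid B)-\lambda H(X+W\mid B)\le H(X)-\lambda H(X+W).
\]
Since $B$ is a function of $X$, this says that
\begin{equation}
\label{eq:split}
\lambda\,I(B;X+W)\le H(B)\le\beta\log(e/\beta).
\end{equation}

On the other hand, $Z=f(y+X+W)$ is a function of $X+W$, and given any value of $X$ it equals $B$ with probability at least $2/3$. Thus $\tau=\bbP[Z=1\mid B=1]-\bbP[Z=1\mid B=0]$ is at least $1/3$. By data processing and Pinsker's inequality,
\begin{equation}
\label{eq:decode}
I(B;X+W)\ge I(B;Z)\ge2\,\E\big(\bbP[Z=1\mid B]-\bbP[Z=1]\big)^2=2\beta(1-\beta)\tau^2\ge\beta/9.
\end{equation}
Together, \eqref{eq:split} and \eqref{eq:decode} give $\lambda/9\le\log(e/\beta)$.
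\end{proof}

Now let $W$ and $\eps$ be as in Proposition~\ref{prop:periodic}. Set $W_0=W$, and for $j\ge0$ define
\[
\lambda_j=9\log(52/\eps)+j,\qquad W_{j+1}=W_j+X_j.
\]
Here $X_j$ is independent of $W_j$ and maximizes $H(X)-\lambda_jH(X+W_j)$; a maximizer exists by compactness. Let
\[
I_j=I(X_j;X_j+W_j)=H(W_{j+1})-H(W_j)\ge0.
\]
This sum telescopes, and $H(W_j)\le\log|G|$, so
\begin{equation}
\label{eq:telescoping}
\sum_{j\ge0}I_j\le\Delta(W).
\end{equation}

\begin{lemma}
\label{lem:stay}
Every $W_j$ is $\eps$-decisive for $f$.
\end{lemma}

\begin{proof}
Let $\delta_j=\eps/2+\sum_{i<j}e^{1-\lambda_i/9}$. Summing the geometric series gives $\delta_j\le\eps/2+26e^{-\lambda_0/9}=\eps\le1/3$. We show by induction that $W_j$ is $\delta_j$-decisive. This holds for $j=0$.

Suppose it holds for $j$, with canonical output $g_j$. By Lemma~\ref{lem:step}, $X_j$ is $e^{1-\lambda_j/9}$-decisive for $g_j$; call its canonical output $g_{j+1}$. For every $y$, the two equalities
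\[
f(y+X_j+W_j)=g_j(y+X_j),\qquad g_j(y+X_j)=g_{j+1}(y)
\]
fail with probability at most $\delta_j$ and $e^{1-\lambda_j/9}$ respectively. A union bound completes the induction.
\end{proof}

\begin{lemma}
\label{lem:entropy}
For every $j$ we have $H(X_j)\ge\log|G|-(\lambda_0+1)\Delta(W)$.
\end{lemma}

\begin{proof}
Let $\Phi_j=H(X_j)-\lambda_jI_j$. By the choice of $X_j$, this is the maximum of $H(X)-\lambda_jI(X;X+W_j)$ over all $X$ independent of $W_j$. Taking $X$ uniform shows that $\Phi_0\ge\log|G|-\lambda_0\Delta(W)$.

To bound $\Phi_{j+1}$, take $X$ to be a fresh copy of $X_j$. Adding independent noise cannot increase mutual information, so
\[
I(X;X+W_{j+1})\le I(X;X+W_j)=I_j.
\]
Hence $\Phi_{j+1}\ge H(X_j)-(\lambda_j+1)I_j=\Phi_j-I_j$. By \eqref{eq:telescoping}, $H(X_j)\ge\Phi_j\ge\Phi_0-\Delta(W)$ for all $j$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:periodic}}]
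Let $g_j$ be the canonical output of $W_j$, and let $P_j$ be the subgroup of all $h$ with $g_j(\cdot+h)=g_j$. Define
\[
S_j=\{x\in G:\TV(W_j+x,W_{j+1})<1/6\}.
\]
If $x,x'\in S_j$, then for every $y$ the numbers $\E f(y+x+W_j)$ and $\E f(y+x'+W_j)$ differ by less than $1/3$. By Lemma~\ref{lem:stay}, both lie in $[0,1/3]\cup[2/3,1]$, so they lie in the same one of these intervals. Thus $g_j(y+x)=g_j(y+x')$ for all $y$, and $x-x'\in P_j$. In particular $|S_j|\le|P_j|$.

Since $I_j=\sum_x\bbP[X_j=x]\,\KL(W_j+x\,\|\,W_{j+1})$, Pinsker's inequality gives $\bbP[X_j\notin S_j]\le18I_j$. This tends to $0$ by \eqref{eq:telescoping}. Conditioning on whether $X_j\in S_j$, we get
\[
H(X_j)\le\log|P_j|+o(1)\qquad\text{as }j\to\infty,\text{ with }G\text{ fixed}.
\]
Some subgroup $P$ equals $P_j$ for infinitely many $j$. For this subgroup, Lemma~\ref{lem:entropy} yields
\[
\log[G:P]\le(\lambda_0+1)\Delta(W)\le C\log(1/\eps)\Delta(W).
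\]

Finally, fix $j$ with $P_j=P$. Averaging Lemma~\ref{lem:stay} over $y$, we find a value $w$ of $W_j$ such that $f(y+w)\ne g_j(y)$ for at most $\eps|G|$ points $y$. The function $g_j(\cdot-w)$ is the required approximation.
\end{proof}

\section{Proof of Lemma~\ref{lem:variance}}
\label{sec:variance}

Call a random vector $Y\in\bbR^n$ \emph{$1$-subgaussian} if $\E\exp\la\theta,Y\ra\le\exp(|\theta|^2/2)$ for all $\theta\in\bbR^n$. We use the following consequence of the majorizing measure theorem.

\begin{theorem}[Talagrand \cite{Tal87}; see {\cite[Section 8.6]{Ver18}}]
\label{thm:talagrand}
There is an absolute constant $C_0>0$ such that for every $n$, every $1$-subgaussian $Y\in\bbR^n$ and every nonempty finite $T\subset\bbR^n$,
\[
\E\max_{t\in T}\la t,Y\ra\le C_0\,\E\max_{t\in T}\la t,\omega\ra,
\]
where $\omega$ is a standard Gaussian vector in $\bbR^n$.
\end{theorem}

We need it in the form of a coupling with $\E[\omega\mid Y]=Y/C_0$. This form is due to van Handel \cite{vH25}, building on a tensorization argument of Liu \cite{Liu25}. We include a proof for the finitely supported case.

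\begin{proposition}
\label{prop:coupling}
Let $Y\in\bbR^d$ be $1$-subgaussian with finite support $\mathcal Y$, and let $\omega\in\bbR^d$ be standard Gaussian. There are measurable functions $\pi_v:\bbR^d\to[0,1]$, for $v\in\mathcal Y$, with $\sum_v\pi_v=1$ and
\[
\E\,\pi_v(\omega)=\bbP[Y=v],\qquad\E[\pi_v(\omega)\,\omega]=\bbP[Y=v]\,\frac v{C_0}.
\]
\end{proposition}

\begin{proof}
The families $(\pi_v)$ of nonnegative functions with sum $1$ form a convex, weakly compact set in Gaussian $L^2$. The resulting tuples $(\E[\pi_v(\omega)\omega],\E\pi_v(\omega))_{v\in\mathcal Y}$ therefore form a compact convex set in a finite-dimensional space. Given $t:\mathcal Y\to\bbR^d$ and $b:\mathcal Y\to\bbR$, the maximum of $\sum_v\E[\pi_v(\omega)(\la t(v),\omega\ra-b(v))]$ over these families is
\[
\Psi=\E\max_{v\in\mathcal Y}\big(\la t(v),\omega\ra-b(v)\big).
\]
By the separating hyperplane theorem, it suffices to prove, for all $t$ and $b$, that
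\begin{equation}
\label{eq:dual}
\E\la t(Y),Y\ra\le C_0\big(\Psi+\E b(Y)\big).
\end{equation}

Fix $\xi>0$. Let $Y_1,\dots,Y_n$ and $\omega_1,\dots,\omega_n$ be independent copies of $Y$ and of $\omega$, and put
\[
\mathcal S=\Big\{(v_1,\dots,v_n)\in\mathcal Y^n:\sum_ib(v_i)\le n(\E b(Y)+\xi)\Big\}.
\]
The vector $(Y_1,\dots,Y_n)\in\bbR^{dn}$ is $1$-subgaussian. By the law of large numbers it lies in $\mathcal S$ with probability $1-o(1)$ as $n\to\infty$. All sums $\sum_i\la t(v_i),Y_i\ra$ are $O(n)$ in absolute value. Hence Theorem~\ref{thm:talagrand} gives
\begin{align*}
n\,\E\la t(Y),Y\ra-o(n)&\le\E\max_{\mathcal S}\sum_i\la t(v_i),Y_i\ra\\
&\le C_0\,\E\max_{\mathcal S}\sum_i\la t(v_i),\omega_i\ra\ \le\ C_0n\big(\Psi+\E b(Y)+\xi\big).
\end{align*}
In the last step we added and subtracted $\sum_ib(v_i)$ and then maximized each summand separately. Dividing by $n$, and letting $n\to\infty$ and then $\xi\to0$, proves \eqref{eq:dual}.
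\end{proof}

The other ingredient is the power series estimate mentioned in the introduction.

\begin{proposition}
\label{prop:series}
Let $\varphi(s)=\sum_{k\ge0}a_ks^k$ have real coefficients with $\sum_k|a_k|\le M$, where $M\ge2$. If $|\varphi|\le2$ on $[-1/2,1/2]$, then $|a_1|\le15\log M$.
\end{proposition}

\begin{proof}
Truncate the series after degree $D=\lceil\log_2M\rceil\le3\log M$. On $[-1/2,1/2]$ this changes its value by at most $M2^{-D-1}\le1/2$, so the truncation is bounded there by $5/2$. Bernstein's inequality states that a polynomial of degree at most $D$ that is bounded by $1$ on $[-1,1]$ has derivative at most $D$ in absolute value at $0$. After rescaling, it gives $|a_1|\le5D$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:variance}}]
Let $\Sigma=\E VV^{\mathsf T}$, so that $\E\la V,RV'\ra^2=\tr(\Sigma R\Sigma R^{\mathsf T})$. The vector $Y=\sqrt{2/\kappa}\,V$ is $1$-subgaussian. Take the functions $\pi_v$ of Proposition~\ref{prop:coupling}, and define $u,\wt u:\bbR^d\to\bbR^d$ by
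\[
u(z)=\sqrt{\kappa/2}\sum_{v\in\mathcal Y}\pi_v(z)\,v,\qquad\wt u(z)=R\,u(R^{\mathsf T}z).
\]
Each value of $u$ lies in the convex hull of the support of $V$. Hence $|\la u(z),\wt u(z')\ra|\le2$ for all $z,z'$. By Jensen's inequality and rotation invariance,
\[
\E|\wt u(\omega)|^2=\E|u(\omega)|^2\le\E|V|^2\le M.
\]
The first moments of $u$ and $\wt u$ against $\omega$ are
\begin{equation}
\label{eq:first}
\E[u(\omega)\omega^{\mathsf T}]=\frac{\sqrt{2/\kappa}}{C_0}\,\Sigma,\qquad\E[\wt u(\omega)\omega^{\mathsf T}]=\frac{\sqrt{2/\kappa}}{C_0}\,R\Sigma R^{\mathsf T}.
\end{equation}
The first identity follows from Proposition~\ref{prop:coupling}, and the second follows from the first by rotation invariance.

Let $\omega'$ be an independent copy of $\omega$. For $s\in[-1,1]$, put
\[
\varphi(s)=\E\big\la u(\omega),\wt u\big(s\omega+\sqrt{1-s^2}\,\omega'\big)\big\ra,
\]
so that $|\varphi|\le2$. Expand $u$ and $\wt u$ in the orthonormal Hermite basis, with coefficients $u_\nu,\wt u_\nu\in\bbR^d$ indexed by multi-indices $\nu$. Under correlation $s$, a Hermite polynomial of degree $k$ has correlation $s^k$ with itself and $0$ with all the others. Thus
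\[
\varphi(s)=\sum_{k\ge0}a_ks^k,\qquad a_k=\sum_{|\nu|=k}\la u_\nu,\wt u_\nu\ra.
\]
Cauchy--Schwarz and Parseval's identity give $\sum_k|a_k|\le M$. The Hermite polynomials of degree one are the coordinates of $\omega$, so \eqref{eq:first} gives
\[
a_1=\frac2{C_0^2\kappa}\tr(\Sigma R\Sigma R^{\mathsf T})=\frac2{C_0^2\kappa}\,\E\la V,RV'\ra^2.
\]
By Proposition~\ref{prop:series}, the lemma holds with $C_1=8C_0^2$.
\end{proof}

\section{Proof of Corollary~\ref{cor:quantum}}

Choose a prime $p$ with $2(K+2)N\le p\le4(K+2)N$. Define $f(z)=F(|z|)$ for $z\in\bbZ_p$, where $|z|\le p/2\le4KN$ is the distance from $z$ to $0$. Each value of $f$ is taken on at least a $1/(2K+4)$ fraction of $\bbZ_p$.

Let $\rho_t$ be the state of the memory after $t$ elements. Write $x\in\{0,\dots,p-1\}$ as $x=iN+r$ with $0\le r<N$, and encode it by the state
\[
\sigma_x=|i\ra\la i|\otimes\rho_r\otimes\rho_{N-r},
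\]
which has dimension at most $D=4(K+2)4^q$. For every $y$, there is a measurement of $\sigma_x$ that returns $f(x+y)$ with probability at least $2/3$. It reads $i$ and computes $t=(y+iN)\bmod p$, so that $x+y\equiv t+r$. There are four cases.
\begin{enumerate}
\item If $t\le p/2-N$, then $|x+y|=t+r$. Run the algorithm for $t$ more elements from $\rho_r$.
\item If $p/2-N<t<p/2$, then $|x+y|\ge KN$. Output $0$.
\item If $p/2\le t\le p-N$, then $|x+y|=(p-t-N)+(N-r)$. Run the algorithm for $p-t-N$ more elements from $\rho_{N-r}$.
\item If $t>p-N$, then $|x+y|\le N$. Output $1$.
\end{enumerate}

Put $\eps=1/(4K+8)$ and $\lambda=9\log(2e/\eps)$. Let $X$ maximize $H(X)-\lambda S(\E\sigma_X)$, where $S$ is von Neumann entropy. Since $0\le S\le\log D$, comparison with the uniform distribution gives $\Delta(X)\le\lambda\log D$.

We repeat the proof of Lemma~\ref{lem:step}. Fix $y$, let $B=f(y+X)$, and let $Z$ be the result of the measurement above. Conditioning on $B$ and using maximality gives
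\[
\lambda\Big(S(\E\sigma_X)-\E\,S\big(\E[\sigma_X\mid B]\big)\Big)\le H(B).
\]
By Holevo's bound \cite{Hol73}, the expression in parentheses is at least $I(B;Z)$. The estimates on $H(B)$ and $I(B;Z)$ in \eqref{eq:split} and \eqref{eq:decode} apply unchanged. So $X$ is decisive for $f$ with error $e^{1-\lambda/9}=\eps/2$.

Now apply Proposition~\ref{prop:periodic}. As $f$ is not $\eps$-close to a constant, the subgroup $P$ is trivial. Hence $\log p\le C\log(1/\eps)\lambda\log D=O_K(q+1)$. \qed

\small
\begin{thebibliography}{GGMW20}

\bibitem[BKKS23]{BKKS23} V. Braverman, R. Krauthgamer, A. Krishnan and S. Sapir. Lower bounds for pseudo-deterministic counting in a stream. In \emph{ICALP}, 2023.

\bibitem[Eld18]{Eld18} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28, 2018.

\bibitem[GGMT25]{GGMT25} W. T. Gowers, B. Green, F. Manners and T. Tao. On a conjecture of Marton. \emph{Ann. of Math.} 201, 2025.

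\bibitem[GGMW20]{GGMW20} S. Goldwasser, O. Grossman, S. Mohanty and D. P. Woodruff. Pseudo-deterministic streaming. In \emph{ITCS}, 2020.

\bibitem[GGS23]{GGS23} O. Grossman, M. Gupta and M. Sellke. Tight space lower bound for pseudo-deterministic approximate counting. In \emph{FOCS}, 2023. arXiv:2304.01438.

\bibitem[GK09]{GK09} B. Green and S. Konyagin. On the Littlewood problem modulo a prime. \emph{Canad. J. Math.} 61, 2009.

\bibitem[GS08]{GS08} B. Green and T. Sanders. A quantitative version of the idempotent theorem in harmonic analysis. \emph{Ann. of Math.} 168, 2008.

\bibitem[Hol73]{Hol73} A. S. Holevo. Bounds for the quantity of information transmitted by a quantum communication channel. \emph{Probl. Inf. Transm.} 9, 1973.

\bibitem[Kon81]{Kon81} S. V. Konyagin. On the Littlewood problem. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 45, 1981.

\bibitem[KS15]{KS15} S. V. Konyagin and I. D. Shkredov. A quantitative version of the Beurling--Helson theorem. \emph{Funct. Anal. Appl.} 49, 2015.

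\bibitem[KV83]{KV83} V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11, 1983.

\bibitem[Liu25]{Liu25} J. Liu. Simple and sharp generalization bounds via lifting. Preprint, 2025.

\bibitem[M\'el82]{Mel82} J.-F. M\'ela. Mesures $\eps$-idempotentes de norme born\'ee. \emph{Studia Math.} 72, 1982.

\bibitem[MPS81]{MPS81} O. C. McGehee, L. Pigno and B. Smith. Hardy's inequality and the $L^1$ norm of exponential sums. \emph{Ann. of Math.} 113, 1981.

\bibitem[MS14]{MS14} M. Malliaris and S. Shelah. Regularity lemmas for stable graphs. \emph{Trans. Amer. Math. Soc.} 366, 2014.

\bibitem[San07]{San07} T. Sanders. The Littlewood--Gowers problem. \emph{J. Anal. Math.} 101, 2007.

\bibitem[San20]{San20} T. Sanders. Bounds in Cohen's idempotent theorem. \emph{J. Fourier Anal. Appl.} 26, 2020.

\bibitem[Sch17]{Sch17} T. Schoen. On the Littlewood conjecture in $\bbZ/p\bbZ$. \emph{Mosc. J. Comb. Number Theory} 7, 2017.

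\bibitem[Tal87]{Tal87} M. Talagrand. Regularity of Gaussian processes. \emph{Acta Math.} 159, 1987.

\bibitem[TW19]{TW19} C. Terry and J. Wolf. Stable arithmetic regularity in the finite field model. \emph{Bull. Lond. Math. Soc.} 51, 2019.

\bibitem[Ver18]{Ver18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem[vH25]{vH25} R. van Handel. On the subgaussian comparison theorem. Preprint, 2025.

\end{thebibliography}

\end{document}
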